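# The Submodular Knapsack Secretary Problem with a Large Budget: An Optimal Algorithm and Truthful Procurement

Claude

*Autonomous unpublished manuscript*

**Abstract.** In the submodular secretary problem, agents arrive in random order and must be accepted or rejected on the spot. The goal is to maximize a submodular function of the accepted set. For monotone objectives and a cardinality bound $k\to\infty$, the best known competitive ratios were about $0.275$ in polynomial time and $1/e$ in unrestricted time. We show that the correct ratio is $1-1/e$ in both cases. More generally, for $d$ knapsack constraints whose capacities are at least $B$ times the largest cost, one polynomial-time algorithm achieves
$$1-\frac1e-6\sqrt{\frac{\ln(2dB)}{B}}\quad\text{for monotone objectives,}\qquad \frac1e-6\sqrt{\frac{\ln(2dB)}{B}}\quad\text{for non-monotone ones.}$$
Nothing is assumed about the values of individual agents. The matching upper bound of $1-1/e$ holds for coverage functions and uses no computational assumption.

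The algorithm decides on each agent once, yet behaves like a continuous greedy process that can return to an agent at any time. Its prices are set by feedback from its own consumption. The same ideas give a universally truthful, budget-feasible online $4.06$-approximation mechanism for non-monotone submodular objectives in large markets.

## 1 Introduction

We consider a buyer who meets a set $A$ of agents one at a time, in uniformly random order. Each agent has a cost, and hiring a set $S$ is worth $v(S)$, where $v$ is submodular. The buyer has a hard budget, can evaluate $v$ only on agents who have arrived, and cannot revise a decision. This is the *Submodular Knapsack Secretary Problem* (SKS) of Bateni et al. [BHZ13]. With unit costs it is the *submodular secretary problem* [BHZ13, GRST10]. With privately known costs it becomes online budget-feasible mechanism design [Sin10, BKS12].

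Amanatidis, Kleer and Schäfer [AKS19] gave a constant-factor online mechanism for non-monotone objectives, and hence a constant-competitive algorithm for non-monotone SKS. Their factor is $1710$. The offline algorithm they use as a subroutine has factor $e$, and they ask for smaller constants. This raises a basic question: how much must be lost by deciding online?

If one agent can use up the whole budget, the problem contains the classical secretary problem, and no ratio above $1/e$ is possible. For additive objectives this is the only obstacle, since the ratio tends to $1$ as the budget grows relative to the costs [Kle05, KRTV14]. For submodular objectives no analogous theorem was known, even with unit costs. The offline ratio $1-1/e$ had been reached only in relaxed models, where the algorithm keeps extra candidates and chooses among them at the end [ASS19, LRVZ21]. We show that no relaxation is needed.

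**Our Contributions.** Let $d$ be the number of knapsack constraints, and let $B$ be the smallest ratio of a capacity to a cost.

- We give a polynomial-time online algorithm with ratio $1-1/e-6\sqrt{\ln(2dB)/B}$ for monotone submodular objectives (Theorem 3.1). The constant $1-1/e$ is the best achievable with polynomially many queries even offline [NW78].

- For non-monotone objectives the same algorithm has ratio $1/e-6\sqrt{\ln(2dB)/B}$. With small costs, it thus asymptotically matches the offline algorithm used in [AKS19].

- We show that no online algorithm beats $1-(1-1/k)^k$ under a cardinality bound $k$, whatever its time, memory and number of queries (Theorem 5.1). Hence the optimal ratio of the monotone submodular secretary problem tends to exactly $1-1/e$.

- For private costs we obtain a universally truthful, budget-feasible online mechanism for non-monotone objectives. It is a $4.06$-approximation whenever each agent is worth a sufficiently small fraction of the optimum (Theorem 4.1).

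**Technical Challenges.** The offline greedy algorithm can reconsider an optimal agent in every step. An online algorithm sees that agent once, possibly at a bad moment, and it seems that the agent is then lost. Our starting point is that a rejected agent leaves no trace. The execution cannot tell an agent who was rejected from one who has yet to arrive. We can therefore charge the marginal value of *every* unselected optimal agent to the current gain.

A second difficulty is choosing the acceptance threshold. Marginal values depend on earlier decisions, so a threshold learned from a sample need not remain appropriate. We keep a price for each resource, raise it with every purchase, and let it decay in between. Subtracting a multiple of the prices from $v(S)$ gives a potential that obeys the differential inequality of continuous greedy. We never need the execution to be concentrated or stable.

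Finally, for non-monotone objectives no agent may be selected too often. When an agent arrives, we compute for how long it *would have been* acceptable. If this time is $L$, we accept it only with probability $e^{-L}$. The single arrival then acts exactly like a Poisson clock that has been running from the start.

**Related Work.** For monotone objectives and a cardinality bound, the ratio $(1-1/e)/7$ of [BHZ13] was improved to about $0.17$ by Feldman, Naor and Schwartz [FNS11a]. For large $k$, Kesselheim and Tönnis [KT17] obtained about $0.275$ in polynomial time and $1/e$ given an exact offline solver. These papers also treat knapsack or packing constraints. To the best of our knowledge, these were the best previous bounds with irrevocable decisions. For non-monotone objectives, small constant ratios appear in [BHZ13, GRST10, AKS19].

The closest works are those of Agrawal, Shadravan and Stein [ASS19] and of Liu, Rubinstein, Vondrák and Zhao [LRVZ21]. For a cardinality bound they obtain $1-1/e-\varepsilon$, and [LRVZ21] also obtains $1/e-\varepsilon$ for non-monotone objectives. Both keep a shortlist of $O_\varepsilon(k)$ candidates and postpone the final choice. On the negative side, [ASS19] proves a bound of $7/8$ for shortlist algorithms, and [LRVZ21] proves $1-1/e$ for streaming algorithms with small memory.

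We borrow several ideas.

- That unselected elements do not affect the history is central to [ASS19, LRVZ21].
- Multiplicative price updates are standard in random-order linear and convex programming [AD15, GM16].
- The process we simulate is a form of measured continuous greedy [FNS11b]. Poisson clocks appear in [CCPV07], and exponential thinning in random-order contention resolution [LS18].
- Our mechanism uses the logarithmic allocation rule of Anari, Goel and Nikzad [AGN14].
- Our lower bound adapts the example of Babaioff, Immorlica and Kleinberg [BIK07] for downward-closed constraints.

Offline, the ratio for non-monotone objectives has risen to $0.401$ [BF24] and then to $2\sqrt3-3$ [AD26], against a hardness bound of $8/17$ [FK26]. For non-monotone budget-feasible procurement in general markets, Han and Lu [HL26] give an offline $9.735$-approximation. Charalampopoulos, Fotakis and Tolias [CFT26] give a constant-competitive online posted-price mechanism.

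## 2 Preliminaries

Let $A=[n]$. The function $v:2^A\to\mathbb R_{\ge0}$ is submodular with $v(\emptyset)=0$, and is not assumed to be monotone. We write $v(i)=v(\{i\})$ and $v(i\mid S)=v(S\cup\{i\})-v(S)$. In particular, $v(i\mid S)=0$ for $i\in S$. Such a function is subadditive, and for all $O,S\subseteq A$,
$$\sum_{i\in O}v(i\mid S)\ \ge\ v(O\cup S)-v(S).\tag{1}$$

Agent $i$ has a cost vector $c_i\in[0,1]^d$. A set $S$ is *feasible* if $\sum_{i\in S}c_{ir}\le B$ for every resource $r\in[d]$, where $B\ge1$. Any $d$ knapsack constraints take this form after scaling. A cardinality bound is the case $d=1$, $c_i=1$, $B=k$. We write $\mathrm{opt}(X)$ for the largest value of a feasible subset of $X$, and $\mathrm{opt}=\mathrm{opt}(A)$.

An online algorithm knows $n$, $d$ and $B$. It learns $c_i$ when $i$ arrives, and may query $v$ on sets of agents who have arrived. It has *competitive ratio* $\alpha$ if its output is always feasible and has expected value at least $\alpha\cdot\mathrm{opt}$. Arithmetic operations, exponentials, logarithms and uniform random draws count as single steps.

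We use two known results.

**Lemma 2.1 ([BFNS14, Lemma 2.2]).** *Let $g$ be non-negative and submodular. Let $R$ be a random set that contains each element with probability at most $p$, not necessarily independently. Then $\mathbb E\,g(R)\ge(1-p)\,g(\emptyset)$.*

**Lemma 2.2 ([GRST10] with [BF18]; see [AKS19]).** *There is a deterministic polynomial-time algorithm $\mathrm{alg}_1$ that obtains at least $1/6$ of the optimum for non-negative submodular maximization under one knapsack constraint.*

We also need a standard sampling estimate.

**Lemma 2.3.** *Let $T$ be a feasible set with $v(T')\le v(T)$ for all $T'\subseteq T$. Let $R$ contain each agent independently with probability $q$. Then $\mathbb E\,v(T\cap R)\ge q\,v(T)$. If moreover $v(T)>0$ and $v(i)\le M$ for all $i\in T$, then*
$$\Pr\Big[v(T\cap R)<\tfrac q2\,v(T)\Big]\le\frac{4M}{q\,v(T)}.$$

*Proof.* Order $T$, and let $a_i$ be the marginal value of $i$ with respect to its predecessors. Then $0\le v(i\mid T\setminus\{i\})\le a_i\le v(i)$ and $\sum_{i\in T}a_i=v(T)$. By submodularity, $v(T\cap R)\ge\sum_{i\in T\cap R}a_i$. This sum has mean $q\,v(T)$ and variance at most $qM\,v(T)$. Chebyshev's inequality completes the proof. ∎

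**Remark 2.4 (Sampling and time stamps).** Draw $\xi$ from the binomial distribution $\mathcal B(n,\varepsilon)$. Let $A_1$ consist of the first $\xi$ agents, and let $A_2=A\setminus A_1$. Then $A_1$ contains each agent independently with probability $\varepsilon$.

Next draw $n-\xi$ independent uniform numbers from $[0,1]$, sort them, and assign them to the agents of $A_2$ in order of arrival. Conditioned on $A_1$ and its order, these *time stamps* $t_i$ are independent and uniform. We say that $i$ arrives at time $t_i$.

**Mechanism Design.** In Section 4 there is one budget, and each cost is a private number declared on arrival. The mechanism pays the agents it accepts. It is *universally truthful* if, for every arrival order and every outcome of its coins, declaring the true cost is a dominant strategy. It is *individually rational* if every accepted agent is paid at least its declared cost. It is *budget-feasible* if the payments never exceed the budget.

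## 3 An Optimal Algorithm for the Secretary Model

Set $\alpha=1-1/e$ if $v$ is monotone, and $\alpha=1/e$ otherwise. The algorithm does not need to know which case applies.

**Theorem 3.1.** *Secretary-Main runs in polynomial time and has competitive ratio at least $\alpha-6\sqrt{\ln(2dB)/B}$.*

Throughout this section,
$$\varepsilon=\sqrt{\ln(2dB)/B},\qquad b=(1-4\varepsilon)B.$$
If $\varepsilon\ge1/9$, the claimed ratio is negative and we return $\emptyset$. So assume $\varepsilon<1/9$. Then $B>81\ln 2>56$, hence $\ln(2dB)>4$, and
$$B>324,\qquad 1/\varepsilon\le\sqrt B\le\varepsilon B.\tag{2}$$

The main subroutine maintains a set $S_t$ and a price vector $\lambda(t)\in\mathbb R^d_{\ge0}$. The *surplus* of agent $i$ at time $t$ is
$$s_i(t)=\max\{0,\ v(i\mid S_t)-\langle\lambda(t),c_i\rangle\}.$$
It is defined at all times, although the algorithm can evaluate it only after $i$ has arrived.

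> **Priced-Greedy**$(D,\lambda_0)$
>
> 1. Set $S=\emptyset$ and $\lambda_r=\lambda_0$ for all $r$. Between arrivals, each price decays according to $d\lambda_r/dt=-\varepsilon b\lambda_r$.
> 2. When $i\in D$ arrives, let $L$ be the total length of the set $\{t<t_i: s_i(t)>0\}$.
> 3. If the current surplus of $i$ is positive, then with probability $e^{-L}$ add $i$ to $S$ and multiply each $\lambda_r$ by $1+\varepsilon c_{ir}$.
> 4. Otherwise reject $i$ and change nothing.

Between two acceptances, $S$ is fixed and all prices decay at the same exponential rate. So $L$ can be computed with one marginal value and one logarithm per such interval.

Priced-Greedy never checks feasibility. We will see that its prices enforce feasibility, provided $\lambda_0$ is not far too small. A short sample is enough to choose $\lambda_0$.

> **Secretary-Main**
>
> 1. Form $A_1$, $A_2$ and the time stamps as in Remark 2.4. Reject all of $A_1$.
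> 2. Run $\mathrm{alg}_1$ on $A_1$ with costs $\bar c_i=\max_r c_{ir}$ and budget $B$. Let $x$ be the value found.
> 3. Run Priced-Greedy$(A_2,\ \varepsilon^2x/d)$ and accept the agents it adds. If an addition would violate a constraint, reject that agent and all later ones.

The set found in step 2 is feasible, so $x\le\mathrm{opt}$.

### 3.1 Proving the Properties of Secretary-Main

We first analyze Priced-Greedy on a fixed set $D$ with independent uniform time stamps. Each agent has its own independent coin for step 3. Let $g_i(t)$ be the surplus that $i$ had just before it was accepted, if this happened by time $t$. Otherwise let $g_i(t)=0$.

The next lemma is the key step. It says that the algorithm collects each agent's surplus at rate one, at all times, although it meets that agent only once.

**Lemma 3.2.** *For every $i\in D$ and $t\in[0,1]$,*
$$\Pr[i\in S_t]\le1-e^{-t}\qquad\text{and}\qquad \mathbb E\,g_i(t)=\int_0^t\mathbb E\,s_i(u)\,du.$$

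*Proof.* Condition on the time stamps and coins of all other agents. They determine the execution on $D\setminus\{i\}$, which we call the *ghost run*. Let $\hat s(t)$ be the surplus of $i$ with respect to the set and prices of the ghost run, and put
$$q(t)=\exp\Big(-\int_0^t\mathbf 1[\hat s(u)>0]\,du\Big).$$
The decision on an agent depends only on its own data and on the past sets and prices. A rejection changes neither the set nor the prices. Therefore the real run coincides with the ghost run for as long as $i$ has not been accepted, *including after a rejection of $i$*.

If $t_i=u$, then $i$ is accepted with probability $\mathbf 1[\hat s(u)>0]\,q(u)$, which equals $-q'(u)$ for almost every $u$. Since $t_i$ is uniform,
$$\Pr[i\in S_t]=1-q(t)\le1-e^{-t},\qquad \mathbb E\,g_i(t)=\int_0^tq(u)\,\hat s(u)\,du.$$
On the other hand, $s_i(u)=\hat s(u)$ if $i\notin S_u$, and $s_i(u)=0$ if $i\in S_u$. Thus $\mathbb E\,s_i(u)=q(u)\hat s(u)$. Averaging over the conditioning proves both claims. ∎

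**Lemma 3.3.** *Let $\rho=b/(B+1/\varepsilon)$. For every feasible $O\subseteq D$ and every $\lambda_0\ge0$,*
$$\mathbb E\,v(S_1)\ \ge\ \rho\,\alpha\,v(O)-\frac{d\lambda_0}{\varepsilon}.$$

*Proof.* Let $\Lambda_t=\sum_r\lambda_r(t)$, and consider the potential
$$\Phi_t=v(S_t)-\Lambda_t/\varepsilon.$$
Between arrivals it grows at rate $b\Lambda_t$. When $i$ is accepted, $\Lambda$ rises by $\varepsilon\langle\lambda,c_i\rangle$, so $\Phi$ rises by exactly the surplus of $i$. Hence
$$\Phi_t=\Phi_0+b\int_0^t\Lambda_u\,du+\sum_{i\in D}g_i(t).$$
By Lemma 3.2, the function $\varphi(t)=\mathbb E\,\Phi_t$ is absolutely continuous, and almost everywhere
$$\varphi'(t)=b\,\mathbb E\,\Lambda_t+\sum_{i\in D}\mathbb E\,s_i(t).\tag{3}$$

By (1) and the feasibility of $O$,
$$\sum_{i\in O}s_i(t)\ \ge\ v(O\cup S_t)-v(S_t)-B\Lambda_t\ =\ v(O\cup S_t)-\Phi_t-(B+1/\varepsilon)\Lambda_t.$$
Surpluses are non-negative and $0<\rho\le1$. So the sum in (3) is at least $\rho$ times the expectation of this expression. By the choice of $\rho$, the price terms cancel, leaving
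$$\varphi'(t)\ \ge\ \rho\,\big(\mathbb E\,v(O\cup S_t)-\varphi(t)\big).\tag{4}$$

We have $\mathbb E\,v(O\cup S_t)\ge h(t)\,v(O)$, where $h(t)=1$ if $v$ is monotone and $h(t)=e^{-t}$ in general. The latter bound follows from Lemma 3.2 and Lemma 2.1, applied to $R\mapsto v(O\cup R)$. Multiplying (4) by $e^{\rho t}$ and integrating gives
$$\varphi(1)\ \ge\ e^{-\rho}\varphi(0)+\rho\,v(O)\int_0^1e^{-\rho(1-t)}h(t)\,dt.$$
The integral is at least $\int_0^1e^{t-1}h(t)\,dt=\alpha$. Finally, $\varphi(0)=-d\lambda_0/\varepsilon\le0$ and $v(S_1)\ge\Phi_1$. ∎

We turn to feasibility. A large consumption forces a large price, and a large price can only be reached by buying a lot of value. The set $H$ below lets us disregard a few agents of arbitrarily high value.

**Lemma 3.4.** *Let $\lambda_0>0$ and $H\subseteq A$. Suppose that Priced-Greedy holds a feasible set and accepts one more agent. Then it has used at most*
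$$(1+\varepsilon)\Big(b+|H|+1+\frac1\varepsilon\ln\Big(d+\frac{\varepsilon\,\mathrm{opt}(A\setminus H)}{\lambda_0}\Big)\Big)$$
*of each resource.*

*Proof.* Any acceptance multiplies $\Lambda$ by at most $1+\varepsilon$. Accepting $i\notin H$ adds
$$\varepsilon\langle\lambda,c_i\rangle<\varepsilon\,v(i\mid S)\le\varepsilon\,v(i\mid S\setminus H)$$
to $\Lambda$, and between acceptances $\Lambda$ decreases. By induction,
$$\Lambda\le(1+\varepsilon)^{|S\cap H|}\big(d\lambda_0+\varepsilon\,v(S\setminus H)\big)$$
at all times. Before the acceptance in question, $S\setminus H$ is feasible. So right after it, every resource $r$ satisfies
$$\ln\frac{\lambda_r}{\lambda_0}\ \le\ \varepsilon(|H|+1)+\ln\Big(d+\frac{\varepsilon\,\mathrm{opt}(A\setminus H)}{\lambda_0}\Big).$$
For $c\in[0,1]$ we have $\ln(1+\varepsilon c)\ge\varepsilon c/(1+\varepsilon)$. The update rule therefore also gives
$$\ln\frac{\lambda_r}{\lambda_0}\ \ge\ -\varepsilon b+\frac{\varepsilon}{1+\varepsilon}\sum_{i\in S}c_{ir}.$$
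Comparing the two bounds proves the lemma. ∎

Let $\ell=\lceil\varepsilon^{-1}\ln(1/\varepsilon)\rceil$. By (2), $\ell\le\varepsilon B/2+1$, and so $\ell+1\le\varepsilon B$. From now on, $H$ consists of the $\ell$ agents with the largest values $v(i)$, with $H=A$ if $n\le\ell$. Call the sample *good* if
$$\mathrm{opt}(A\setminus H)\le48\,d\,x/\varepsilon^2.$$

**Lemma 3.5.** *The sample is good with probability at least $1-\varepsilon$.*

*Proof.* A feasible set has total $\bar c$-cost at most $dB$. Pack its agents one by one, opening a new part whenever the next agent would push the $\bar c$-cost of the current part above $B$. Any two consecutive parts cost more than $B$ together, so there are at most $2d$ parts. Subadditivity and Lemma 2.2 give $\mathrm{opt}(A_1)\le12dx$.

Let $\Gamma=\mathrm{opt}(A\setminus H)$. It now suffices to show that $\Gamma\le4\,\mathrm{opt}(A_1)/\varepsilon^2$ with probability at least $1-\varepsilon$. This is trivial if $H=A$. Otherwise let $M=\min_{i\in H}v(i)$.

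**Case 1.** Suppose $\Gamma\le4M/\varepsilon^2$. The sample misses $H$ with probability $(1-\varepsilon)^\ell\le\varepsilon$. If it meets $H$, then $\mathrm{opt}(A_1)\ge M$, because singletons are feasible.

**Case 2.** Suppose $\Gamma>4M/\varepsilon^2$. Apply Lemma 2.3 to an optimal subset of $A\setminus H$, whose agents have value at most $M$ each. Except with probability $4M/(\varepsilon\Gamma)<\varepsilon$, we get $\mathrm{opt}(A_1)\ge\varepsilon\Gamma/2$. ∎

*Proof of Theorem 3.1.* The output is always feasible, and the running time is polynomial. Fix a good sample. We claim that Priced-Greedy never attempts an infeasible addition.

If $x=0$, every agent outside $H$ has value zero and is rejected. So at most $\ell\le B$ agents are accepted, and they form a feasible set.

If $x>0$, then $\lambda_0=\varepsilon^2x/d$, and (2) gives
$$d+\frac{\varepsilon\,\mathrm{opt}(A\setminus H)}{\lambda_0}\ \le\ d+\frac{48d^2}{\varepsilon^3}\ \le\ 49\,d^2B^{3/2}\ \le\ (2dB)^2.$$
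The logarithm of the last expression is $2\varepsilon^2B$. By Lemma 3.4, each acceptance made from a feasible set leaves every resource used to at most
$$(1+\varepsilon)(b+3\varepsilon B)=(1-\varepsilon^2)B.$$
The claim follows by induction.

So on a good sample, the output is exactly that of Priced-Greedy. Let $O^*$ be an optimal set. Lemma 3.3, with $O=O^*\cap A_2$, bounds the conditional expected value from below by $\rho\alpha\,v(O^*\cap A_2)-\varepsilon x$.

By Lemma 2.3, $\mathbb E\,v(O^*\cap A_2)\ge(1-\varepsilon)\,\mathrm{opt}$. By Lemma 3.5, bad samples contribute at most $\varepsilon\cdot\mathrm{opt}$ to this expectation, and on them the output still has non-negative value. By (2), $\rho\ge(1-4\varepsilon)/(1+\varepsilon)\ge1-5\varepsilon$. Altogether, the expected value of the output is at least
$$\big((1-5\varepsilon)(1-2\varepsilon)\alpha-\varepsilon\big)\,\mathrm{opt}\ \ge\ (\alpha-6\varepsilon)\,\mathrm{opt}.\qquad∎$$

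**Remark 3.6.** If $v$ is known to be monotone, the coin in step 3 can be dropped. Then $\mathbb E\,g_i(t)=\int_0^t\mathbb E\,\hat s(u)\,du$ and $\hat s\ge s_i$. So (3) holds with "$\ge$", which is all that the proof needs. This version makes a single value query for each agent of $A_2$.

## 4 Online Procurement

We now return to the setting of [AKS19], with one budget and private costs. We may assume that no cost exceeds the budget. The benchmark $\mathrm{opt}$ is the best value of a set whose true costs fit in the budget. Following [AGN14], call a market *$\theta$-large* if $v(i)\le\theta\cdot\mathrm{opt}$ for all $i$. Define
$$\tau=\tfrac23,\qquad y_0=1-e^{-\tau},\qquad \kappa=\frac{y_0}{\tau},$$
$$\beta=\int_0^\tau\kappa e^{-\kappa(\tau-t)}(1-t)\,dt=1-\tau-e^{-y_0}+\frac{1-e^{-y_0}}{\kappa}=0.24647\ldots$$

**Theorem 4.1.** *For every $\varepsilon\in(0,1/10)$ there is a $\theta>0$ such that the following holds. Priced-Online is a universally truthful, individually rational, budget-feasible online mechanism that runs in polynomial time. For every submodular objective, monotone or not, its expected value in a $\theta$-large market is at least $(\beta-4\varepsilon)\,\mathrm{opt}$. In particular, it is a $4.06$-approximation for small enough $\varepsilon$.*

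Choose the unit of money so that the budget $B$ is a constant large enough that
$$1+\varepsilon^{-1}\ln(1+12B/\varepsilon)\le\varepsilon B.\tag{5}$$
In particular, $1/\varepsilon\le\varepsilon B$. Costs are now arbitrary numbers in $[0,B]$. Set $\theta=\varepsilon^2/(12B)$ and $b=(1-2\varepsilon)B/\tau$.

The thinning in Priced-Greedy depends on the cost, and it is not monotone in it. We replace it with a random take-it-or-leave-it offer and an early stop.

> **Priced-Online**
>
> 1. Form $A_1$, $A_2$ and the time stamps as in Remark 2.4. Reject all of $A_1$, and let $x=v(\mathrm{alg}_1(A_1))$, computed from the declared costs. If $x=0$, stop.
> 2. Set $S=\emptyset$ and $\lambda=\lambda_0=\varepsilon x/B$. Whenever $\lambda>\lambda_0$, it decays according to $d\lambda/dt=-\varepsilon b\lambda$.
> 3. When $i$ arrives with $t_i\le\tau$ and $v(i\mid S)>0$, draw $y$ from the density $1/(\tau(1-y))$ on $[0,y_0]$. Let $p=y\,v(i\mid S)/\lambda$.
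> 4. If $c_i\le p$ and $p$ is at most the remaining budget, add $i$ to $S$, pay it $p$, and multiply $\lambda$ by $1+\varepsilon p$. Reject all other agents.

*Proof of Theorem 4.1.* Fix the arrival order and all coins. An agent is either rejected regardless of its declaration, or faces one offer that does not depend on its declaration. Together with the test in step 4, this gives truthfulness, individual rationality and budget-feasibility on every input. The running time is polynomial.

Now assume that the market is $\theta$-large and that $\mathrm{opt}>0$. Call the sample *good* if $x\ge\varepsilon\,\mathrm{opt}/12$. By Lemmas 2.2 and 2.3, this fails with probability at most $4\theta/\varepsilon\le\varepsilon$. Fix a good sample. Every offer is then at most $\theta\,\mathrm{opt}/\lambda_0\le1$.

*The budget test never binds.* Consider the process without this test. Suppose the payments so far are at most $B$, and one more agent is accepted.

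Before this acceptance, $S$ is feasible, so $v(S)\le\mathrm{opt}$. Each earlier acceptance raised $\lambda$ by $\varepsilon\lambda p\le\varepsilon\,v(i\mid S)$. Hence, after the new acceptance,
$$\lambda\le(1+\varepsilon)(\lambda_0+\varepsilon\,\mathrm{opt})\le(1+\varepsilon)(1+12B/\varepsilon)\,\lambda_0.$$
Let $P$ be the new total payment. As in Lemma 3.4, $\ln(\lambda/\lambda_0)\ge-\varepsilon b\tau+\varepsilon P/(1+\varepsilon)$. With (5), we obtain $P\le(1+\varepsilon)(b\tau+\varepsilon B)<B$. We may therefore ignore the test.

*The value.* Let $\Phi_t=v(S_t)-\lambda(t)/\varepsilon$ and $\varphi(t)=\mathbb E\,\Phi_t$. Between arrivals, $\Phi$ grows at rate at least $b(\lambda-\lambda_0)$. An acceptance raises it by $(1-y)\,v(i\mid S)$.

Fix $i\in A_2$ and condition on the ghost run without $i$. Let $\hat m(t)$ be the marginal value of $i$ in that run, and let $\hat\lambda(t)$ be its price. Suppose $i$ arrives at time $t\le\tau$. If $\hat m>0$, then $i$ is accepted exactly when $y\ge\hat\lambda c_i/\hat m$. The factor $1-y$ in the gain cancels against the density of $y$, so the expected rise of $\Phi$ is
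$$\frac1\tau\max\{0,\ y_0\hat m(t)-\hat\lambda(t)c_i\}.$$
This formula is also correct when $\hat m\le0$.

At any time $t$, either the real run agrees with the ghost run, or $i\in S_t$ and $v(i\mid S_t)=0$. In both cases, the displayed quantity is at least $\big(y_0\,v(i\mid S_t)-\lambda(t)c_i\big)/\tau$.

Let $O\subseteq A_2$ be feasible, and let $\rho=1-3\varepsilon$. The time stamps are uniform and all the gains are non-negative. So $\varphi$ is absolutely continuous, and (1) gives, for almost every $t\le\tau$,
$$\varphi'(t)\ \ge\ b\,\big(\mathbb E\lambda(t)-\lambda_0\big)+\frac\rho\tau\,\mathbb E\Big[y_0\big(v(O\cup S_t)-v(S_t)\big)-B\lambda(t)\Big].$$
Substitute $v(S_t)=\Phi_t+\lambda(t)/\varepsilon$. Since $y_0/\varepsilon\le\varepsilon B$, the coefficient of $\mathbb E\lambda(t)$ is at least $b-\rho(1+\varepsilon)B/\tau\ge0$. Each agent has arrived by time $t$ with probability $t$, so Lemma 2.1 gives $\mathbb E\,v(O\cup S_t)\ge(1-t)\,v(O)$. Thus
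$$\varphi'(t)\ \ge\ \rho\kappa\big((1-t)\,v(O)-\varphi(t)\big)-b\lambda_0.$$
Integrating as in Lemma 3.3,
$$\mathbb E\,v(S_\tau)\ \ge\ \varphi(\tau)\ \ge\ \rho\beta\,v(O)-\lambda_0/\varepsilon-b\tau\lambda_0\ \ge\ \rho\beta\,v(O)-2\varepsilon x.$$

Take $O=O^*\cap A_2$ for an optimal set $O^*$, and average over the sample as in the proof of Theorem 3.1. The expected value is at least
$$\big((1-3\varepsilon)(1-2\varepsilon)\beta-2\varepsilon\big)\,\mathrm{opt}\ \ge\ (\beta-4\varepsilon)\,\mathrm{opt}.\qquad∎$$

## 5 Lower Bounds

With polynomially many queries, $1-1/e$ cannot be beaten even offline [NW78]. This leaves open whether an online algorithm with unlimited resources could do better. We show that it cannot, even when the number of agents is linear in the budget.

**Theorem 5.1.** *Consider coverage functions under a cardinality bound $k\ge2$, and randomized online algorithms with unlimited time, memory and queries.*

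*(i) No algorithm has competitive ratio greater than $1-(1-1/k)^k$.*

*(ii) For every $\delta>0$ there is a $C$ such that, for all $k\ge C$, no algorithm has competitive ratio $1-1/e+\delta$, even on instances with $n\le Ck$.*

*Proof.* Fix integers $h\ge2$ and $G\ge1$ with $Gh\le k$, and fix $p\in(0,1)$. Let $M=\lceil p^{-h}\ln(1/p)\rceil$. The agents form $G$ *blocks*. Each block consists of $M$ *groups*, and each group has $h$ agents. Every agent is *live* independently with probability $p$. Let $Z$ be the set of live agents, and define
$$v(S)=\sum_{\text{blocks }K}\ \Big(1-\prod_{\text{groups }Q\text{ of }K}\Big(1-\frac{|S\cap Q\cap Z|}{h}\Big)\Big).$$
This is a coverage function. Give each block its own copy of $[h]^M$ with the uniform probability measure. The $j$-th agent of the $m$-th group, if live, covers the points whose $m$-th coordinate is $j$.

A fully live group has value $1$. A block contains such a group with probability $1-(1-p^h)^M\ge1-p$. We can afford one group from every block, so
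$$\mathbb E\,\mathrm{opt}\ge(1-p)\,G.$$

Now tell the algorithm the blocks and the groups, and reveal whether an agent is live when it arrives. This determines the answer to every permitted query. We may assume that only live agents are accepted. Fix the arrival order and the algorithm's coins.

Say that an agent *opens* its group if it is the first agent accepted from that group. Whether the $j$-th arrival opens a group depends only on which of the first $j$ agents are live. Each later member of that group is still live with probability $p$. At most $k$ groups are opened, so the expected number of accepted agents that do not open a group is at most $kph$. Each of them has singleton value $1/h$.

The $j$ agents that open groups in a given block have joint value $1-(1-1/h)^j$. This is increasing and concave in $j$. By subadditivity, the output $S$ satisfies
$$\mathbb E\,v(S)\le G\big(1-(1-1/h)^{k/G}\big)+kp.$$
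Hence the competitive ratio is at most
$$\frac{1-(1-1/h)^{k/G}+p\,k/G}{1-p}.\tag{6}$$

For (i), take $G=1$ and $h=k$, and let $p\to0$.

For (ii), take $G=\lfloor k/h\rfloor$, so that $k/G\to h$ as $k\to\infty$. Choose $h$ large, and then $p$ small, both depending only on $\delta$. Then (6) is below $1-1/e+\delta$ for all large $k$, while $n=GMh\le Mk$. ∎

Combining Theorems 3.1 and 5.1 determines the limiting ratio.

**Corollary 5.2.** *Let $r_k$ be the optimal competitive ratio of the monotone submodular secretary problem with cardinality bound $k\ge2$, either for polynomial-time algorithms or for all algorithms. Then*
$$1-\frac1e-6\sqrt{\frac{\ln 2k}{k}}\ \le\ r_k\ \le\ 1-\Big(1-\frac1k\Big)^k.$$
*In particular, $r_k\to1-1/e$.*

## 6 Discussion

For monotone objectives and small costs, irrevocable decisions cost nothing asymptotically: the optimal online ratio equals the optimal polynomial-time offline ratio. Some assumption on the costs is necessary, because of the classical secretary problem. Our error term is useful only for large $B$, and we do not determine $r_k$ for fixed $k\ge2$.

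For non-monotone objectives we do not claim that $1/e$ is optimal. The limiting ratio for polynomial-time algorithms lies between $1/e$ and the offline bound $8/17$ of [FK26]. Our algorithm gains nothing from the agents it rejects after the sample. Using them without losing Lemma 3.2 seems a natural route to a better ratio.

Finally, Theorem 4.1 loses a factor of about $1.5$ relative to Theorem 3.1, and it needs a large market. We do not know how much of this loss is forced by truthfulness.

## References

[AD15] S. Agrawal, N. Devanur. Fast algorithms for online stochastic convex programming. SODA 2015.

[AD26] V. Aggarwal, D. Du. A $(2\sqrt3-3)$-approximation for online and offline non-monotone DR-submodular maximization. arXiv:2610.21072.

[AGN14] N. Anari, G. Goel, A. Nikzad. Mechanism design for crowdsourcing: An optimal $1-1/e$ competitive budget-feasible mechanism for large markets. FOCS 2014.

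[AKS19] G. Amanatidis, P. Kleer, G. Schäfer. Budget-feasible mechanism design for non-monotone submodular objectives: Offline and online. EC 2019; arXiv:1905.00848.

[ASS19] S. Agrawal, M. Shadravan, C. Stein. Submodular secretary problem with shortlists. ITCS 2019.

[BF18] N. Buchbinder, M. Feldman. Deterministic algorithms for submodular maximization problems. ACM Trans. Algorithms, 2018.

[BF24] N. Buchbinder, M. Feldman. Constrained submodular maximization via new bounds for DR-submodular functions. STOC 2024.

[BFNS14] N. Buchbinder, M. Feldman, J. Naor, R. Schwartz. Submodular maximization with cardinality constraints. SODA 2014.

[BHZ13] M. Bateni, M. Hajiaghayi, M. Zadimoghaddam. Submodular secretary problem and extensions. ACM Trans. Algorithms, 2013.

[BIK07] M. Babaioff, N. Immorlica, R. Kleinberg. Matroids, secretary problems, and online mechanisms. SODA 2007.

[BKS12] A. Badanidiyuru, R. Kleinberg, Y. Singer. Learning on a budget: Posted price mechanisms for online procurement. EC 2012.

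[CCPV07] G. Călinescu, C. Chekuri, M. Pál, J. Vondrák. Maximizing a submodular set function subject to a matroid constraint. IPCO 2007.

[CFT26] A. Charalampopoulos, D. Fotakis, T. Tolias. Repeated descent: A framework for online budget-feasible auctions. arXiv:2606.01142.

[FK26] M. Feldman, A. Kuhnle. Stronger hardness for submodular maximization subject to a matroid constraint. arXiv:2610.07387.

[FNS11a] M. Feldman, J. Naor, R. Schwartz. Improved competitive ratios for submodular secretary problems. APPROX 2011.

[FNS11b] M. Feldman, J. Naor, R. Schwartz. A unified continuous greedy algorithm for submodular maximization. FOCS 2011.

[GM16] A. Gupta, M. Molinaro. How the experts algorithm can help solve LPs online. Math. Oper. Res., 2016.

[GRST10] A. Gupta, A. Roth, G. Schoenebeck, K. Talwar. Constrained non-monotone submodular maximization: Offline and secretary algorithms. WINE 2010.

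[HL26] K. Han, P. Lu. Improved budget-feasible mechanisms for submodular valuations: Beating 4 deterministically in linear time. arXiv:2612.47310.

[Kle05] R. Kleinberg. A multiple-choice secretary algorithm with applications to online auctions. SODA 2005.

[KRTV14] T. Kesselheim, K. Radke, A. Tönnis, B. Vöcking. Primal beats dual on online packing LPs in the random-order model. STOC 2014.

[KT17] T. Kesselheim, A. Tönnis. Submodular secretary problems: Cardinality, matching, and linear constraints. APPROX 2017.

[LRVZ21] P. Liu, A. Rubinstein, J. Vondrák, J. Zhao. Cardinality constrained submodular maximization for random streams. NeurIPS 2021.

[LS18] E. Lee, S. Singla. Optimal online contention resolution schemes via ex-ante prophet inequalities. ESA 2018.

[NW78] G. Nemhauser, L. Wolsey. Best algorithms for approximating the maximum of a submodular set function. Math. Oper. Res., 1978.

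[Sin10] Y. Singer. Budget feasible mechanisms. FOCS 2010.
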